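\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\vol}{\mathrm{vol}}
\begin{document}

\title[Generic tameness of smooth equations]{Generic tameness of smooth equations and applications to reaction-diffusion equations and cut loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

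\begin{abstract}
By a theorem of Simon, bounded solutions of $\partial_tu=\Delta u+f(u)$ on a bounded domain converge to an equilibrium when $f$ is analytic. We prove that the same holds for a generic $f\in C^\infty(\R)$. The nonlinearity is chosen once and for all: it works on every smooth bounded domain, in every dimension, however degenerate the equilibria are.

We deduce this from a transfer principle. If countably many constructions depend continuously on smooth data and turn analytic data into analytic functions, then for generic smooth data their outputs are definable in a single polynomially bounded o-minimal structure. Among the other consequences: (i) for a generic smooth metric on a closed manifold, all cut loci are finite polyhedra, and those of points have finitely many topological types; (ii) the nodal sets in any finite sum of its eigenspaces have finitely many topological types; (iii) flows of generic smooth vector fields are definable on bounded time intervals. These statements remain true under a prescribed compact group of symmetries.
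\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{A motivating example}\label{s:motivation}
Let $\Omega\subset\R^N$ be a bounded domain with smooth boundary and let $f\in C^\infty(\R)$. Consider the reaction-diffusion equation
\begin{equation}\label{e:heat}
\partial_tu=\Delta u+f(u)\qquad\text{in }(0,\infty)\times\Omega,
\end{equation}
with homogeneous Dirichlet or Neumann condition. This is a gradient flow, so a bounded solution approaches the set of equilibria as $t\to\infty$. The \emph{convergence problem} asks whether it approaches a single equilibrium.

The answer is positive if $N=1$ \cite{zelenyak,matano}, and in any dimension if $f$ is analytic \cite{simon}. On the other hand, on any domain of dimension at least two there is a smooth nonlinearity $f(x,u)$ for which some bounded solution has a continuum of limit points \cite{PR,PS}. One expects this behaviour to be exceptional. When $f$ may depend on $x$, this is confirmed by transversality: generically all equilibria are nondegenerate, hence isolated.

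For the spatially homogeneous equation \eqref{e:heat} this argument is not available. On a ball, every nonradial equilibrium belongs to a continuum of equilibria, whatever $f$ is. The situation is worse if the domain is chosen after $f$. Suppose for instance that $f(c)=0$ and $f'(c)>0$ for some $c$, which is an open condition on $f$. For the Neumann problem on a ball of $\R^3$ of suitable radius, the linearization at the equilibrium $c$ has a kernel of dimension as large as one likes. We are thus led to the following question.
\begin{center}
\emph{For a generic smooth $f=f(u)$, does every bounded solution of \eqref{e:heat} converge?}
\end{center}
To our knowledge this was open even when $\Omega$ is an arbitrary domain fixed in advance. We answer it positively, for all domains at once. The proof leaves the degenerate equilibria in place, and shows that their singularities are as tame as in the analytic case. The reason is quite general, and it applies to several other problems.

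\subsection{Main results}\label{s:main}
Spaces of smooth functions carry the topology of uniform convergence of all derivatives on compact sets. Analytic means real analytic. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

\begin{theorem}\label{t:heat}
There is a dense $G_\delta$ set $R\subset C^\infty(\R)$, containing all analytic functions, with the following property. Let $f\in R$, let $N\geq1$, and let $\Omega\subset\R^N$ be any bounded domain with smooth boundary. Then every bounded classical solution $u$ of \eqref{e:heat}, with Dirichlet or Neumann condition, converges in $C^2(\overline\Omega)$ to an equilibrium $\varphi$ as $t\to\infty$. Moreover $\|u(t)-\varphi\|_{L^2}=O(t^{-\gamma})$ for some $\gamma>0$.
\end{theorem}

Theorem \ref{t:strong} below extends this to gradient systems with symmetries on compact Riemannian manifolds. It also gives the \L ojasiewicz--Simon inequality at every equilibrium.

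To state the general principle, we recall some vocabulary from \cite{vdD}. A \emph{structure} consists of a Boolean algebra of subsets of $\R^n$ for each $n$, the whole collection containing the semialgebraic sets and being stable under products and linear projections. Its members are called \emph{definable}, and a map is definable if its graph is. A set described by a first-order formula in terms of definable sets is definable. The structure is \emph{o-minimal} if the definable subsets of $\R$ are the finite unions of points and intervals. It is \emph{polynomially bounded} if each definable function $\R\to\R$ has at most polynomial growth at $+\infty$.

We call a structure \emph{tame} if it is o-minimal and polynomially bounded, and if it defines the restriction of every analytic function to every compact box in its domain. The subanalytic sets give the basic example.

In the next definition, $P$ is a Polish space and $A\subset P$ is a dense subset. In practice $P$ is a space of smooth data, and $A$ consists of the analytic ones.

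\begin{definition}[Admissible family]\label{d:admissible}
An admissible family in $n$ variables consists of a locally compact separable metric space $\Lambda$, an open set $O\subset P\times\Lambda\times\R^n$, and a function $F:O\to\R$ such that:
\begin{enumerate}[(i)]
\item $F(p,\lambda,x)$ is smooth in $x$, and $\partial_x^\alpha F$ is continuous on $O$ for every multi-index $\alpha$;
\item $F(p,\lambda,x)$ is analytic in $x$ whenever $p\in A$.
\end{enumerate}
\end{definition}

Only continuity is required in $p$ and $\lambda$, and there is no transversality assumption. The space $\Lambda$ may be infinite-dimensional, for example a set of functions that is compact by the Arzel\`a--Ascoli theorem. This is what will allow us to treat all domains simultaneously.

\begin{theorem}[Transfer principle]\label{t:transfer}
Let $\F$ be a countable set of admissible families. There is a dense $G_\delta$ set $R$, with $A\subset R\subset P$, such that for each $p\in R$ there is a tame structure which defines all the functions
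$$
F(p,\lambda,\cdot)_{|B},
$$
where $(\Lambda,O,F)\in\F$, $\lambda\in\Lambda$, and $B$ is a compact box with $\{(p,\lambda)\}\times B\subset O$.
\end{theorem}

\begin{remark}
One cannot ask $R$ to contain an open set, even for $P=C^\infty(\R)$ and $F(p,x)=p(x)$. Indeed, the functions $Q(x)+\varepsilon e^{-1/x^2}\sin(1/x)$, with $Q$ a polynomial and $\varepsilon\neq0$, are dense. Their restrictions to $[-1,1]$ are not definable in any o-minimal structure.
\end{remark}

\subsection{Applications}\label{s:applications}
Besides Theorem \ref{t:heat}, we derive three consequences of Theorem \ref{t:transfer}. Each holds on a closed manifold, within the class of objects invariant under a given compact group.
\begin{enumerate}[(i)]
\item \emph{Cut loci} (Section \ref{s:cut}). The distance function of a generic smooth metric is definable. Hence the cut locus of \emph{every} point is a finite polyhedron, and only finitely many topological types occur. This holds throughout a generic compact finite-dimensional family of metrics.
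\item \emph{Nodal sets} (Section \ref{s:nodal}). For a generic smooth metric and any $k$, the nodal sets of linear combinations of the first $k$ Laplace eigenfunctions have finitely many topological types.
\item \emph{Flows} (Section \ref{s:flows}). The flow of a generic smooth family of vector fields is definable on bounded time intervals, jointly in time, space and parameters.
\end{enumerate}

\subsection{Open questions}
Our results concern Baire category in the $C^\infty$ topology. They say nothing about the remaining meagre set of data, and they leave the following questions unanswered.
\begin{enumerate}
\item Does Theorem \ref{t:heat} hold for a prevalent set of nonlinearities? Our argument gives no estimate of measure.
\item Does it hold for generic $f\in C^r(\R)$ with $r$ finite? We use full Taylor series in an essential way.
\item Does the set of metrics all of whose cut loci are triangulable contain an open dense set?
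\end{enumerate}

\subsection{Bibliography}
The convergence problem is surveyed in \cite{polacik} and \cite{HJ}. Without analyticity, convergence is known when the kernels of the linearizations have dimension at most one \cite{HR}, for positive solutions on a ball \cite{HP}, and for generic initial data \cite{lions}. Generic nondegeneracy of equilibria is known when one perturbs the domain or an $x$-dependent term \cite{ST,BP,henry}, and for $f=f(u)$ on an interval \cite{BC}. Theorem \ref{t:heat} restricts neither the solution nor the domain.

Simon's method \cite{simon} reduces the gradient inequality for the energy to the same inequality for a function of finitely many variables. It has been formulated in great generality, see \cite{chill,HJ} and the recent versions for analytic functionals in \cite{DRSS,AH}. The reduction and the convergence argument in Section \ref{s:proofheat} are Simon's. What we add is the finite-dimensional inequality for generic smooth $f$.

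O-minimality of the real field with generic smooth functions restricted to a cube was obtained by Grigoriev \cite{grigoriev}, and by Le Gal \cite{legal} for functions of one variable. Their arguments use the fact that the jets of a function at distinct points can be prescribed independently. The solution maps of differential equations do not have this property, and Theorem \ref{t:transfer} does not need it. Like Le Gal, and Le Gal and Rolin \cite{LR}, we prove that a certain system of algebras of germs is quasianalytic, and then apply the work of Rolin, Speissegger and Wilkie \cite{RSW}; see also \cite{BM}. We obtain quasianalyticity from the density of analytic data and from compactness. This step is related to Mazurkiewicz's classical observation that a generic continuous function is quasianalytic in the sense of Bernstein, a class studied in \cite{plesniak}. Earlier work on the other applications is discussed in Section \ref{s:applic}.

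\subsection{Organization of the paper}
Section \ref{s:applic} derives the applications listed above from Theorem \ref{t:transfer}. That theorem is proved in Section \ref{s:prooftransfer}, and Theorem \ref{t:heat} is proved in Section \ref{s:proofheat}. The three sections can be read independently, except that Section \ref{s:proofheat} uses fact (T3) below.

\section{Applications}\label{s:applic}
We use three standard facts, valid in every tame structure.
\begin{enumerate}[(T1)]
\item If $Y\subset X$ are compact definable sets, then $(X,Y)$ is homeomorphic to a pair formed by a finite simplicial complex and a subcomplex \cite[Chapter 8]{vdD}.
\item If $T$, $X$ and $Y\subset T\times X$ are definable, then the pairs $(X,Y_t)$, $t\in T$, fall into finitely many homeomorphism types \cite[Chapter 9]{vdD}. Every definable set has finitely many connected components.
\item If $\Gamma$ is a definable $C^1$ function near $x_0\in\R^k$, then there are $C>0$ and $\theta\in(0,\frac12)$ such that
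$$
|\Gamma(x)-\Gamma(x_0)|^{1-\theta}\leq C|\nabla\Gamma(x)|
$$
near $x_0$. This is the polynomially bounded case of Kurdyka's inequality \cite{kurdyka}.
\end{enumerate}

Throughout this section, $M\subset\R^L$ is a closed connected analytic submanifold, and $G$ is a compact Lie group, possibly trivial, acting analytically on $M$. Recall that every closed smooth manifold is diffeomorphic to an analytic submanifold of a Euclidean space. We also fix a closed analytic submanifold $S$ of a Euclidean space, which serves as a parameter space. It may be a point or a finite set.

Analytic elements are dense among smooth families $(g_s)_{s\in S}$ of $G$-invariant metrics on $M$. To see this, extend the family to a smooth family of symmetric tensors on the ambient spaces, approximate it by a polynomial one, restrict to $M$, and average over $G$. Averaging is a continuous projection, and it preserves analyticity since $G$ is compact and acts analytically. The same proof applies to invariant vector fields, with orthogonal projection onto $TM$ in place of restriction.

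All admissible families in this section have $\Lambda$ reduced to a point. When their variable ranges over an analytic manifold, we read them in a countable analytic atlas.

\subsection{Cut loci}\label{s:cut}
Cut loci of analytic metrics are triangulable \cite{buchner1}, whereas those of smooth metrics need not be \cite{GS}. The cut locus of a base point fixed in advance was studied for generic metrics by Buchner \cite{buchner2} and Wall \cite{wall}, by means of singularity theory. In the following statement, the metric is chosen before the point or the submanifold. We write $d_s$ and $\Cut_s$ for the distance and the cut locus of $g_s$.

\begin{corollary}[Generic tameness of the distance]\label{c:cut}
For a generic smooth family $(g_s)_{s\in S}$ of $G$-invariant metrics on $M$, the function $(s,x,y)\mapsto d_s(x,y)$ is definable in a tame structure. Consequently:
\begin{enumerate}[(i)]
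\item for every $s\in S$ and every closed analytic submanifold $Z\subset M$, in particular every point and every $G$-orbit, $\Cut_s(Z)$ is a subcomplex of a finite triangulation of $M$;
\item the pairs $(M,\Cut_s(x))$, with $(s,x)\in S\times M$, have finitely many homeomorphism types;
\item the metric spheres $\{y\mid d_s(x,y)=r\}$ are finite polyhedra, with finitely many homeomorphism types as $s,x,r$ vary.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $P$ be the space of families. It is an open subset of a separable Fr\'echet space, hence Polish. Let $A$ consist of the analytic families. For $(s,x,v)\in S\times TM$, consider $g_s(v,v)$ and the $L$ coordinates of $\exp_x^{g_s}(v)$. They are admissible, by the theorems on smooth and analytic dependence for ordinary differential equations. We apply Theorem \ref{t:transfer} to them and take a family in $R$.

The set of $(s,x,v)$ with $g_s(v,v)^{1/2}\leq\operatorname{diam}(M,g_s)$ is compact. It is therefore contained in a finite union $K$ of images of compact boxes under our analytic parametrizations. The set $K$, and the restrictions to $K$ of the above functions, are definable. By the Hopf--Rinow theorem,
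$$
d_s(x,y)=\min\bigl\{g_s(v,v)^{1/2}\ \big|\ (s,x,v)\in K,\ \exp_x^{g_s}(v)=y\bigr\},
$$
so the distance is definable.

A closed analytic submanifold $Z$ is definable, and hence so is $d_s(Z,\cdot)$. A point $y\notin Z$ lies outside $\Cut_s(Z)$ exactly when the minimizing geodesics from $Z$ to $y$ remain minimizing beyond $y$. Since minimizing curves have no corners, this is equivalent to
$$
\exists y'\neq y,\qquad d_s(Z,y')=d_s(Z,y)+d_s(y,y').
$$
Thus the compact set $\Cut_s(Z)$ is definable, and so is $\{(s,x,y)\mid y\in\Cut_s(x)\}$. The three assertions follow from (T1) and (T2).
\end{proof}

\subsection{Nodal sets}\label{s:nodal}
For some smooth metrics, a level set of an eigenfunction has infinitely many components \cite{BLS}, and a combination of two eigenfunctions has infinitely many nodal domains \cite{BCH}. Generically this does not happen, even when symmetries force multiple eigenvalues.

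\begin{corollary}[Generic tameness of eigenfunctions]\label{c:nodal}
For a generic smooth $G$-invariant metric on $M$, all Laplace eigenfunctions are definable in one tame structure. In particular, for each $k$, the pairs $(M,u^{-1}(0))$, with $u$ in the span of the first $k$ eigenfunctions, have finitely many homeomorphism types. The number of nodal domains of such $u$ is bounded.
\end{corollary}

\begin{proof}
Let $\tau>0$ be rational. On the open set of invariant metrics $g$ such that $\tau$ is not an eigenvalue of $-\Delta_g$, let $\Pi_\tau^g$ be the spectral projection onto the eigenvalues smaller than $\tau$. For a monomial $Q$ on $\R^L$, set
$$
F(g,x)=\bigl(\Pi^g_\tau Q_{|M}\bigr)(x).
$$
The projection is a contour integral of the resolvent, which depends continuously on $g$ as an operator on each Sobolev space. Hence all $x$-derivatives of $F$ are continuous. If $g$ is analytic, its eigenfunctions are analytic by elliptic regularity. So we have countably many admissible families.

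For given $g$ and $\tau$, the functions $F(g,\cdot)$ span the finite-dimensional range of $\Pi_\tau^g$, because polynomials are dense in $L^2(M)$. Theorem \ref{t:transfer} gives the first assertion. The others follow from (T2), with the coefficients of $u$ as parameters.
\end{proof}

\subsection{Flows}\label{s:flows}
Questions on generic smooth control systems were the stated motivation of \cite{grigoriev}. Definability of vector fields does not by itself give definability of their flows. The transfer principle does.

\begin{corollary}[Generic tameness of flows]\label{c:flows}
For a generic smooth family $(X_s)_{s\in S}$ of $G$-invariant vector fields on $M$, there is a tame structure which defines, for every $T>0$, the map
$$
S\times[-T,T]\times M\to M,\qquad (s,t,x)\mapsto e^{tX_s}x.
$$
In particular, for fixed $m$ and $T$, the reachable sets
$$
\bigl\{e^{t_mX_{s_m}}\circ\cdots\circ e^{t_1X_{s_1}}x\ \big|\ s_i\in S,\ t_i\geq0,\ t_1+\cdots+t_m\leq T\bigr\},\qquad x\in M,
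$$
are finite polyhedra of finitely many homeomorphism types.
\end{corollary}

\begin{proof}
The coordinates of $e^{tX_s}x$ are admissible families in the variables $(s,t,x)$, so Theorem \ref{t:transfer} applies. The reachable sets are compact and form a definable family. We conclude by (T1) and (T2).
\end{proof}

\section{Proof of Theorem \ref{t:transfer}}\label{s:prooftransfer}
We enlarge $\F$ to a countable set that is stable under the operations used in resolution of singularities. We then show that for generic $p$, no member of the enlarged set has a nonzero flat germ. A germ is \emph{flat} if its whole Taylor series, including the constant term, vanishes.

\subsection{A criterion for o-minimality}
Suppose that for each $n\geq1$ we are given an $\R$-algebra $\C_n$ of germs at $0\in\R^n$ of smooth functions, containing the polynomials. A smooth function $f$ on an open subset of $\R^n$ is \emph{of class $\C$} if, for every $b$ in its domain, the germ at $0$ of $x\mapsto f(b+x)$ lies in $\C_n$. Consider the following conditions.
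\begin{enumerate}[(Q1)]
\item Every germ in $\C_n$ has a representative of class $\C$.
\item If $f\in\C_n$ and $g\in(\C_m)^n$, then $f\circ(g-g(0))\in\C_m$.
\item If $f\in\C_n$, then $\partial_if\in\C_n$ for each $i$.
\item If $f\in\C_n$ vanishes on $\{x_i=0\}$, then $f=x_ig$ for some $g\in\C_n$.
\item If $f\in\C_{n+1}$, $f(0)=0$ and $\partial_{n+1}f(0)\neq0$, then the germ $y$ defined by $f(x,y(x))=0$ and $y(0)=0$ lies in $\C_n$.
\item The only flat germ in $\C_n$ is $0$.
\end{enumerate}

\begin{theorem}[Rolin--Speissegger--Wilkie]\label{t:RSW}
Under conditions {\rm(Q1)--(Q6)}, the structure generated by the restrictions of functions of class $\C$ to compact boxes in their domains is o-minimal and polynomially bounded.
\end{theorem}

This is \cite[Theorems 5.2 and 5.4]{RSW}, applied to the algebras $\C_B$ of restrictions to a compact box $B$ of functions of class $\C$ defined near $B$. The division axiom is stated there for germs $f$ whose Taylor series is divisible by $x_i$. For such a germ, $f_{|x_i=0}$ is flat, hence zero by (Q2) and (Q6), so (Q4) applies.

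\subsection{Operations on admissible families}
We first include all analytic germs. Let $H_n$ be the set of holomorphic functions on the unit polydisc of $\mathbb{C}^n$ which are bounded by $1$ and real at real points. By Montel's theorem it is compact and metrizable for locally uniform convergence. With $\Lambda=H_n\times(0,\infty)^2$, the formula
\begin{equation}\label{e:analytic}
F\bigl(p,(\eta,c,r),x\bigr)=c\,\eta(x/r),\qquad \max_i|x_i|<r,
\end{equation}
defines an admissible family, by Cauchy's estimates. Every analytic germ at $0$ is of this form. We add these families to $\F$, one for each $n$.

Next we describe four operations. In the first three, the new family is taken on the set where its formula makes sense.

\smallskip
\noindent\emph{(a) Composition.} Let $F$ be admissible in $n$ variables, and let $G_1,\ldots,G_n$ be admissible in $m$ variables. Consider
$$
F\Bigl(p,\lambda,a+\bigl(G_i(p,\lambda_i,a_i+x)\bigr)_{1\leq i\leq n}\Bigr),
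$$
with new parameter $(\lambda,a,\lambda_1,a_1,\ldots,\lambda_n,a_n)$. This parameter ranges over a finite product of locally compact separable metric spaces. The domain is open by continuity of the $G_i$. The family is admissible by the chain rule, and because compositions of analytic functions are analytic.

\smallskip
\noindent\emph{(b) Differentiation.} If $F$ is admissible, so is $\partial_iF$.

\smallskip
\noindent\emph{(c) Division.} If $F$ is admissible, consider
$$
\int_0^1\partial_iF\bigl(p,\lambda,a+(x_1,\ldots,tx_i,\ldots,x_n)\bigr)\,dt,
$$
with new parameter $(\lambda,a)$. It is defined when the compact segment of integration lies in the domain of $F$, which is an open condition. It is admissible, since integration over a compact interval preserves both the continuity of derivatives and analyticity.

\smallskip
\noindent\emph{(d) Implicit functions.} Let $F$ be admissible in the variables $(x,y)\in\R^n\times\R$, and set
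$$
Z=\{F=0,\ \partial_yF\neq0\}.
$$
Let $(p_0,\lambda_0,x_0,y_0)\in Z$. There are an open neighbourhood $O'$ of $(p_0,\lambda_0,x_0)$ and a bounded open interval $I\ni y_0$ such that $F$ is defined on $O'\times\overline I$, $\partial_yF$ does not vanish there, and $F$ has opposite signs at the two ends of $I$. So the zero set of $F$ in $O'\times I$ is the graph of a continuous function $Y:O'\to I$. By the implicit function theorem, $Y$ is smooth in $x$, and analytic in $x$ when $p\in A$. The identity
$$
\partial_iY=-(\partial_iF/\partial_yF)(p,\lambda,x,Y)
$$
shows by induction that all its $x$-derivatives are continuous. Thus $Y$ is admissible. Since $Z$ is a separable metric space, countably many of the sets $O'\times I$ cover it. The output of the operation is one such countable set of families $Y$.

\smallskip
Each operation takes finitely many families and produces at most countably many. Iterating, we obtain a countable set $\F^*\supset\F$ of admissible families which is stable under (a)--(d). Note that $\F^*$ does not depend on $p$.

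For $p\in P$, let $\C_n(p)$ be the set of germs at $0$ of the functions $x\mapsto F(p,\lambda,a+x)$, where $F\in\F^*$ has $n$ variables and $(p,\lambda,a)$ lies in its domain.

\begin{lemma}\label{l:closure}
For every $p\in P$, the sets $\C_n(p)$ are $\R$-algebras containing all analytic germs, and they satisfy {\rm(Q1)--(Q5)}. Each function $F(p,\lambda,\cdot)$ with $F\in\F^*$ is of class $\C(p)$.
\end{lemma}

\begin{proof}
The last assertion and (Q1) follow from the definition, since $a$ is arbitrary. Analytic germs are provided by \eqref{e:analytic}. Property (Q2) follows from (a), the constant $-g(0)$ being absorbed in the parameter $a$. Taking for $f$ a suitable polynomial in (Q2), we get stability under sums, products and multiplication by scalars. Properties (Q3) and (Q5) follow from (b) and (d). Finally, if $f$ vanishes on $\{x_i=0\}$, then
$$
f(x)=x_i\int_0^1\partial_if(x_1,\ldots,tx_i,\ldots,x_n)\,dt,
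$$
so (Q4) follows from (c).
\end{proof}

\subsection{Generic absence of flat germs}

\begin{lemma}\label{l:baire}
Let $(\Lambda,O,F)$ be an admissible family. There is a $G_\delta$ set $R_F\supset A$ with the following property. If $p\in R_F$, $(p,\lambda,a)\in O$, and $F(p,\lambda,\cdot)$ is flat at $a$, then $F(p,\lambda,\cdot)$ vanishes near $a$.
\end{lemma}

\begin{proof}
Choose countable collections of closed sets $U\subset P$, of compact sets $K\subset\Lambda$, and of closed balls $B\subset\R^n$, each containing a neighbourhood basis of every point. For each triple with $U\times K\times B\subset O$ and each integer $j\geq1$, let $D(U,K,B,j)$ be the set of $p\in U$ for which there exist $\lambda\in K$ and $a,b\in B$ such that
\begin{equation}\label{e:bad}
\partial_x^\alpha F(p,\lambda,a)=0\quad\text{for all }\alpha,
\qquad\qquad |F(p,\lambda,b)|\geq1/j.
\end{equation}
By Definition \ref{d:admissible}(i), the conditions \eqref{e:bad} define a closed subset of $U\times K\times B\times B$. Since $K\times B\times B$ is compact, its projection $D(U,K,B,j)$ is closed in $P$.

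This closed set does not meet $A$. Indeed, for $p\in A$ the function $F(p,\lambda,\cdot)$ is analytic near the connected set $B$. If it is flat at one point of $B$, it vanishes on $B$.

Let $R_F$ be the complement of the union of these countably many closed sets. It is a $G_\delta$ set containing $A$. Suppose that $F(p,\lambda,\cdot)$ is flat at $a$ and does not vanish identically near $a$. Choose one of our products $U\times K\times B\subset O$ which is a neighbourhood of $(p,\lambda,a)$. Then \eqref{e:bad} holds for some $b\in B$ and some $j$, so $p\notin R_F$.
\end{proof}

\subsection{End of the proof}
Set $R=\bigcap_{F\in\F^*}R_F$. As $\F^*$ is countable, $R$ is a $G_\delta$ set. It contains $A$, so it is dense. For $p\in R$, the algebras $\C_n(p)$ satisfy (Q1)--(Q5) by Lemma \ref{l:closure} and (Q6) by Lemma \ref{l:baire}. Theorem \ref{t:RSW} gives a polynomially bounded o-minimal structure. By Lemma \ref{l:closure}, it defines the restrictions to compact boxes of all analytic functions and of all the functions $F(p,\lambda,\cdot)$. This proves Theorem \ref{t:transfer}. \qed

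\section{Proof of Theorem \ref{t:heat}}\label{s:proofheat}

\subsection{A stronger statement}
Fix $m\geq1$ and a closed subgroup $G\subset O(m)$. Let $P$ be the space of $G$-invariant functions $W\in C^\infty(\R^m)$ with $W(0)=0$, and let $A$ consist of the analytic ones. The space $P$ is a separable Fr\'echet space. Polynomial approximation followed by averaging shows that $A$ is dense.

In this section $M$ is a compact smooth manifold with possibly empty boundary. A \emph{system of coefficients} is a triple $\lambda=(h,a,b)$, where $h$ is a Riemannian metric on $M$, $a:M\to\R$ and $b:M\to\R^m$. We consider
\begin{equation}\label{e:system}
\partial_tu=\Delta_hu+a\,\nabla W(u)+b,\qquad u:(0,\infty)\times M\to\R^m,
\end{equation}
with homogeneous Dirichlet or Neumann condition.

For $1<q<\infty$, let $V^q$ be the Sobolev space $W_0^{1,q}(M;\R^m)$ in the Dirichlet case, and $W^{1,q}(M;\R^m)$ in the Neumann case. Fix $q>\max(2,\dim M)$, let $q'$ be the conjugate exponent, and put
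$$
V=V^q,\qquad H=V^2,\qquad V^\flat=(V^{q'})^*.
$$
There are continuous inclusions $V\subset C^0\cap H$ and $V^\flat\subset H^*$. The energy $E=E_{W,\lambda}:V\to\R$ and its differential $\M=\M_{W,\lambda}:V\to V^\flat$ are
\begin{align*}
E(u)&=\int_M\Bigl(\tfrac12|du|_h^2-aW(u)-b\cdot u\Bigr)\,d\vol_h,\\
\langle\M(u),v\rangle&=\int_M\Bigl(\langle du,dv\rangle_h-a\nabla W(u)\cdot v-b\cdot v\Bigr)\,d\vol_h.
\end{align*}
The equilibria are the zeros of $\M$. They are smooth when $\lambda$ is smooth.

\begin{theorem}\label{t:strong}
There is a dense $G_\delta$ set $R$, with $A\subset R\subset P$, such that the following holds for every $W\in R$, every compact manifold $M$, every smooth system of coefficients, and either boundary condition.
\begin{enumerate}[(i)]
\item For each equilibrium $\varphi$ there are $C>0$ and $\theta\in(0,\frac12)$ such that, for all $u$ near $\varphi$ in $V$,
\begin{equation}\label{e:LS}
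|E(u)-E(\varphi)|^{1-\theta}\leq C\|\M(u)\|_{H^*}.
\end{equation}
\item Each bounded classical solution of \eqref{e:system} converges in $C^2(M)$ to an equilibrium $\varphi$, and $\|u(t)-\varphi\|_{L^2}=O\bigl(t^{-\theta/(1-2\theta)}\bigr)$ with $\theta$ as in (i).
\end{enumerate}
\end{theorem}

For $m=1$ and $G$ trivial, the map $W\mapsto W'$ is a homeomorphism from $P$ onto $C^\infty(\R)$. Theorem \ref{t:heat} is therefore the case $M=\overline\Omega$, $a=1$, $b=0$.

Compact smooth manifolds with boundary have countably many diffeomorphism types. A countable intersection of $G_\delta$ sets containing $A$ is again such a set. So we may fix $M$ and the boundary condition from now on.

Fix also a smooth reference metric $h_*$. For $j\geq1$, let $\Lambda_j$ be the set of systems $(h,a,b)$ with $h\geq h_*/j$ whose three components have Lipschitz norm at most $j$. The norm is taken with respect to $h_*$ and includes the supremum norm. With the topology of uniform convergence, $\Lambda_j$ is compact by the Arzel\`a--Ascoli theorem. Every smooth system of coefficients belongs to some $\Lambda_j$, so we may fix $j$ as well. We write $\Lambda=\Lambda_j$.

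The formulas for $E$ and $\M$ make sense for all $\lambda\in\Lambda$. Since $V\subset C^0$, both maps are smooth in $u$. Their derivatives of every order are continuous in operator norm as functions of $(W,\lambda,u)\in P\times\Lambda\times V$. If $W\in A$, both maps are analytic in $u$, because the Taylor series of $W$ satisfy uniform Cauchy estimates on compact sets. No analyticity of $\lambda$ is involved.

\subsection{Reduction to finitely many variables}
The next lemma is Simon's Lyapunov--Schmidt reduction, made uniform in $(W,\lambda)$.

\begin{lemma}\label{l:reduction}
Let $W_0\in P$, let $\lambda_0\in\Lambda$ be smooth, and let $\varphi_0$ be an equilibrium for $(W_0,\lambda_0)$. There exist open neighbourhoods $\U$ of $(W_0,\lambda_0)$ in $P\times\Lambda$ and $\B$ of $\varphi_0$ in $V$, an open ball $D\subset\R^k$ with $k\geq0$, a continuous map $\xi:\B\to D$, an admissible family $\Gamma:\U\times D\to\R$, and a constant $C$, such that for all $(W,\lambda)\in\U$ and $u\in\B$,
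\begin{align}
|E_{W,\lambda}(u)-\Gamma(W,\lambda,\xi(u))|&\leq C\|\M_{W,\lambda}(u)\|_{H^*}^2,\label{e:red1}\\
|\nabla_x\Gamma(W,\lambda,\xi(u))|&\leq C\|\M_{W,\lambda}(u)\|_{H^*}.\label{e:red2}
\end{align}
\end{lemma}

\begin{proof}
The linearization $L=D\M_{W_0,\lambda_0}(\varphi_0)$ is the sum of $-\Delta_{h_0}$ and a smooth symmetric matrix potential. By the classical $L^q$ theory for smooth coefficients, $1-\Delta_{h_0}$ is an isomorphism $V\to V^\flat$ and $H\to H^*$. Terms of order zero are compact, so $L$ is Fredholm of index zero in both settings. Its kernel consists of smooth functions. Let $\psi_1,\ldots,\psi_k$ be a basis of it, orthonormal in $L^2(h_0)$, and set
$$
\pi u=\bigl(\langle u,\psi_i\rangle_{L^2(h_0)}\bigr)_{1\leq i\leq k}\in\R^k,
\qquad
\iota x=\sum_{i=1}^kx_i\langle\psi_i,\cdot\rangle_{L^2(h_0)}\in V^\flat.
$$
The operator $L_0=L+\iota\pi$ is injective on $H$. Indeed, if $L_0u=0$, pairing with the $\psi_i$ gives $\pi u=0$. Then $Lu=0$, and so $u=0$. Hence $L_0$ is an isomorphism $V\to V^\flat$ and $H\to H^*$.

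Define $\Nn(u)=\M_{W,\lambda}(u)+\iota\pi(u-\varphi_0)$. As $(W,\lambda,u)\to(W_0,\lambda_0,\varphi_0)$, the coefficients of the bilinear form $D\M_{W,\lambda}(u)$ converge uniformly on $M$. Therefore $D\Nn(u)\to L_0$ in both operator norms. We can thus choose $\U$, and a closed ball $\B_0\subset V$ of centre $\varphi_0$ and radius $\rho$, on which
\begin{equation}\label{e:close}
\|\mathrm{Id}-L_0^{-1}D\Nn(u)\|\leq\tfrac12\qquad\text{both as an operator on $V$ and on $H$.}
\end{equation}
Integrating along segments gives, for $u,v\in\B_0$,
\begin{equation}\label{e:lip}
\|u-v\|_H\leq C\|\Nn(u)-\Nn(v)\|_{H^*},
\qquad
\|\M(u)-\M(v)\|_{H^*}\leq C\|u-v\|_H.
\end{equation}

Shrink $\U$ and take a small open ball $D$ centred at $0\in\R^k$, so that
$$
\|L_0^{-1}(\Nn(\varphi_0)-\iota x)\|_V\leq\rho/4\qquad\text{on }\U\times D.
$$
By \eqref{e:close}, the map $u\mapsto u-L_0^{-1}(\Nn(u)-\iota x)$ is a $\frac12$-contraction of $\B_0$. Its fixed point $\Psi(W,\lambda,x)$ lies within distance $\rho/2$ of $\varphi_0$, depends continuously on $(W,\lambda,x)$, and satisfies
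$$
\Nn(\Psi)=\iota x.
$$
Since $D\Nn(\Psi)$ is invertible, the inverse function theorem in Banach spaces shows that $\Psi$ is smooth in $x$, and analytic in $x$ when $W\in A$. We have $D_x\Psi=D\Nn(\Psi)^{-1}\iota$. This is uniformly bounded by \eqref{e:close}. Differentiating the identity repeatedly shows that all $x$-derivatives of $\Psi$ are continuous on $\U\times D$. Consequently
$$
\Gamma(W,\lambda,x)=E_{W,\lambda}\bigl(\Psi(W,\lambda,x)\bigr)
$$
is an admissible family.

Put $\xi(u)=\pi(u-\varphi_0)$, and let $\B$ be the set of interior points $u$ of $\B_0$ with $\xi(u)\in D$. For $u\in\B$, set $v=\Psi(W,\lambda,\xi(u))$. Then $\Nn(u)-\Nn(v)=\M(u)$. By \eqref{e:lip},
$$
\|u-v\|_H\leq C\|\M(u)\|_{H^*},
\qquad
\|\M(w)\|_{H^*}\leq C\|\M(u)\|_{H^*}\quad\text{for all }w\in[u,v].
$$
Integrating $dE=\M$ along the segment $[u,v]$ gives \eqref{e:red1}. Finally,
$$
\partial_{x_i}\Gamma(W,\lambda,\xi(u))=\langle\M(v),\partial_{x_i}\Psi\rangle,
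$$
which gives \eqref{e:red2}.
\end{proof}

\subsection{Proof of Theorem \ref{t:strong}(i)}
Let $\Sigma\subset P\times\Lambda\times V$ be the set of triples $(W,\lambda,\varphi)$ such that $\lambda$ is smooth and $\M_{W,\lambda}(\varphi)=0$. The open sets $\U\times\B$ given by Lemma \ref{l:reduction} cover $\Sigma$. Since $P\times\Lambda\times V$ is separable and metrizable, countably many of them suffice. Let $\F$ be the set of the corresponding families $\Gamma$ with $k\geq1$, and let $R$ be given by Theorem \ref{t:transfer}.

Take $(W,\lambda,\varphi)\in\Sigma$ with $W\in R$, and one of the chosen sets $\U\times\B$ containing it. Write $\Gamma$ for $\Gamma(W,\lambda,\cdot)$ and $x_0=\xi(\varphi)$. By \eqref{e:red1}, $\Gamma(x_0)=E(\varphi)$.

If $k\geq1$, the restriction of $\Gamma$ to a small box around $x_0$ is definable in a tame structure, so it satisfies (T3). If $k=0$, the inequality in (T3) is trivial. Combining it with \eqref{e:red1} and \eqref{e:red2}, we obtain for $u$ near $\varphi$
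\begin{align*}
|E(u)-E(\varphi)|&\leq|\Gamma(\xi(u))-\Gamma(x_0)|+C\|\M(u)\|_{H^*}^2\\
&\leq C\|\M(u)\|_{H^*}^{1/(1-\theta)}+C\|\M(u)\|_{H^*}^2.
\end{align*}
Since $1/(1-\theta)<2$ and $\M(u)$ is small near $\varphi$, this proves \eqref{e:LS}.

\subsection{Proof of Theorem \ref{t:strong}(ii)}
We recall Simon's argument. Let $u$ be a bounded solution. By parabolic regularity, $\{u(t)\mid t\geq1\}$ is bounded in $C^3(M)$. Its closure $K$ in $C^2(M)$ is thus compact, and the topologies of $C^2$, $V$ and $L^2$ coincide on $K$. We have
\begin{equation}\label{e:dissipation}
\frac{d}{dt}E(u(t))=-\|\partial_tu\|_{L^2}^2,
\qquad
\|\M(u(t))\|_{H^*}\leq C\|\partial_tu\|_{L^2}.
\end{equation}
As $E$ is bounded on $K$, there are times $t_n\to\infty$ such that $\|\partial_tu(t_n)\|_{L^2}\to0$ and $u(t_n)$ converges in $C^2$. Its limit $\varphi$ is an equilibrium. The function $e(t)=E(u(t))-E(\varphi)$ is nonincreasing and tends to $0$. If it vanishes at some time, then $u$ is constant from that time on and we are done. So assume $e>0$.

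By (i), there is $\delta>0$ such that \eqref{e:LS} holds at all points of $K$ within $L^2$-distance $\delta$ of $\varphi$. Whenever $\|u(t)-\varphi\|_{L^2}<\delta$, it follows from \eqref{e:dissipation} that
\begin{equation}\label{e:length}
-\frac{d}{dt}e^\theta=\theta e^{\theta-1}\|\partial_tu\|_{L^2}^2\geq c\|\partial_tu\|_{L^2},
\qquad
-\frac{d}{dt}e\geq c\,e^{2-2\theta},
\end{equation}
for some $c>0$. Choose $n$ so large that
$$
\|u(t_n)-\varphi\|_{L^2}+c^{-1}e(t_n)^\theta<\delta.
$$
Integrating the first inequality in \eqref{e:length} shows that there is no first time after $t_n$ at which $\|u(t)-\varphi\|_{L^2}=\delta$. Hence \eqref{e:length} holds for all $t\geq t_n$. Since $\varphi$ is a limit point of the orbit,
$$
\|u(t)-\varphi\|_{L^2}\leq\int_t^\infty\|\partial_su\|_{L^2}\,ds\leq c^{-1}e(t)^\theta\qquad\text{for }t\geq t_n.
$$
So $u(t)\to\varphi$ in $L^2$, and therefore in $C^2$. The second inequality in \eqref{e:length} gives $e(t)=O(t^{-1/(1-2\theta)})$, which yields the stated rate. This completes the proof of Theorem \ref{t:strong}, and of Theorem \ref{t:heat}. \qed

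\end{document}
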